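# Tame bounded domains with finite-volume quotients are symmetric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a quasi-projective variety whose universal cover is a bounded semialgebraic domain, or a bounded domain definable in $\mathbb R_{\mathrm{an,exp}}$, is locally symmetric. The same holds for finite-volume quotients of pseudoconvex domains, and tameness is needed near only one point of the Shilov boundary. The main tool is a Kazhdan–Margulis lemma at the boundary of the domain. We also answer a question of Friedman and Laza: a definable horizontal subvariety of a period domain with a finite-volume quotient is Hermitian symmetric.

## 1. Introduction

Friedman and Laza [FL, Theorem 1] proved that a semialgebraic horizontal subvariety of a period domain is Hermitian symmetric if its arithmetic quotient is strongly quasi-projective. Ullmo and Yafaev [UY] independently proved this inside Shimura varieties. Friedman and Laza relate their result to a conjecture of Kollár and Pardon [KP], in which there is no Hodge theory and the group need not act algebraically. They also ask whether finite volume suffices.

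The best previous results without Hodge theory are the following.

* **Compact quotients.** OpenAI proved that a bounded semialgebraic domain in an affine variety with a compact quotient is symmetric [O1], and proved the Kollár–Pardon conjecture for projective varieties [O2]. Earlier, Vey [V] treated generalized Siegel domains and Frankel [F] treated convex domains.
* **Finite-volume quotients.** Symmetry is known for pseudoconvex domains with $C^2$ boundary (Zimmer [Z], answering a question of Yau) and for convex domains (Kuai–Liu–Wu [KLW]). Pu and Wang [PW] treat a class of domains with piecewise smooth boundary.

The moduli spaces that motivate [FL] are usually non-compact, and semialgebraic boundaries can have cusps and degenerate corners. We handle both difficulties together, in a larger category of domains.

Fix an o-minimal expansion of the real field that admits analytic cell decomposition. Examples are the semialgebraic sets, $\mathbb R_{\mathrm{an}}$ and $\mathbb R_{\mathrm{an,exp}}$ [DM].

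A *bounded domain* will mean a bounded open subset $\Omega$ of an irreducible affine variety $V\subset\mathbb C^N$ of dimension $n\ge1$, with $\Omega_{\rm reg}$ connected. It is *tame at* $q\in\overline\Omega$ if its intersection with some ball about $q$ is definable. Its *Shilov boundary* is the smallest closed subset of $\overline\Omega$ on which every polynomial attains its maximum modulus. It is *locally pseudoconvex* if it meets all sufficiently small coordinate balls of $V_{\rm reg}$ in pseudoconvex sets.

Let $\mu$ be the Carathéodory volume on $\Omega_{\rm reg}$: the pointwise supremum of the pullbacks of Euclidean volume under holomorphic maps to the unit ball of $\mathbb C^n$. It is positive, locally finite and invariant under biholomorphisms. By the Schwarz lemmas, it is dominated up to constants by the Kobayashi–Eisenman volume and by the volumes of the Bergman and complete Kähler–Einstein metrics. Finiteness for $\mu$ is therefore the weakest of these hypotheses.

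**Theorem A.** *Let $\Omega$ be a bounded domain that is tame at some point of its Shilov boundary. Let $\Gamma$ be a group of biholomorphisms acting properly discontinuously. Assume one of the following:*

*(a) $X=\Gamma\backslash\Omega$ is quasi-projective, and $\Omega\to X$ is an unramified covering over a nonempty Zariski open set;*

*(b) $\Omega$ is locally pseudoconvex and $\mu(\Gamma\backslash\Omega_{\rm reg})<\infty$.*

*Then $\Omega$ is smooth and biholomorphic to a bounded symmetric domain, and $\Gamma$ is a lattice in $\operatorname{Aut}\Omega$.*

For non-compact quotients this is new already for semialgebraic domains in $\mathbb C^n$. For compact quotients, both the o-minimal hypothesis and its localization go beyond [O1]. Harish-Chandra realizations are semialgebraic, so we obtain a characterization of locally symmetric varieties.

**Corollary 1.** *The universal cover of a connected normal quasi-projective variety is biholomorphic to a definable bounded domain if and only if it is a bounded symmetric domain.*

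Teichmüller spaces cover quasi-projective varieties. In dimension at least two their automorphism groups are discrete, by Royden and Earle–Kra [EK].

**Corollary 2.** *No bounded realization of a Teichmüller space $\mathcal T_{g,r}$ of dimension at least two is tame at any point of its Shilov boundary.*

Horizontal subvarieties are not given as bounded domains, and we treat them by a separate argument.

**Theorem B.** *Let $Z$ be an irreducible closed horizontal analytic subvariety of a period domain $\mathbf D=\mathbf G(\mathbb R)/\mathbf K$, definable in any o-minimal structure. Suppose that a discrete group $\Gamma\subset\mathbf G(\mathbb R)$ preserves $Z$ and that $\Gamma\backslash Z$ has finite volume for the invariant metric. Then $Z$ is a Hermitian symmetric domain, equivariantly embedded as an orbit of a semisimple subgroup. If $\Gamma\subset\mathbf G(\mathbb Z)$, this subgroup is defined over $\mathbb Q$.*

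This answers question (iv) in the last remark of [FL, §1].

**Method and credit.** Sections 3 and 4 rescale $\Omega$ to a Siegel domain at a suitable boundary point. They adapt the strategy of [O1]: a family of maximization problems, joint limits of normal slices, and analytic discs. We replace its Zariski closures by pluripotential theory and its Puiseux expansions by derivative estimates.

With a compact quotient, the group moves every rescaling point back into a fixed compact set, which identifies $\Omega$ with its limit. In finite volume the points may escape into cusps. Section 5, the main new step, steers them out of the cusps. It follows the idea of Kazhdan and Margulis [KM], although $\Gamma$ is not yet known to lie in a positive-dimensional Lie group acting on $\Omega$.

We do not treat unbounded universal covers.

## 2. Quoted results

**O-minimality.** We use cell decomposition, dimension theory, monotonicity, uniform finiteness and definable choice [D]. We also use generic Whitney regularity [L]: if $S$ and $S'\subset\overline S\setminus S$ are definable smooth submanifolds, then at a dense set of points of $S'$ the tangent space of $S'$ lies in a limit of tangent spaces of $S$.

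**Complex analysis** (see [H], [FG], [J]).

* A countable union of locally pluripolar subsets of $\mathbb C^n$ lies in $\{u=-\infty\}$ for some plurisubharmonic $u\not\equiv-\infty$ on $\mathbb C^n$.
* The polynomial and plurisubharmonic hulls of a compact set coincide.
* Meromorphic functions extend from a Hartogs figure to its polydisc. An open set is pseudoconvex if it contains the polydisc of every biholomorphically embedded Hartogs figure that it contains.
* A pseudoconvex tube with connected base is convex.
* *Continuity principle.* If a continuous path of closed analytic discs has all its boundaries in a pseudoconvex set, and its first disc lies in that set, then all its discs do.
* *Hurwitz's theorem.* Let injective holomorphic maps $f_j$ from a connected $n$-manifold to $\mathbb C^n$ converge locally uniformly to $f$, whose Jacobian is somewhere nonzero. Then $f$ is injective, and each point of its image has a neighbourhood contained in the image of $f_j$ for large $j$.

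**Siegel domains.** A Siegel domain is a set
$$D=\{(z,w)\in\mathbb C^m\times\mathbb C^k:\ \operatorname{Im}w-H(z,z)\in\mathcal C\}.$$
Here $\mathcal C\subset\mathbb R^k$ is a nonempty open convex cone containing no line, and $H$ is Hermitian with $H(z,z)\in\overline{\mathcal C}\setminus\{0\}$ for $z\neq0$. Such a domain is biholomorphic to a bounded domain in $\mathbb C^{m+k}$, so $\operatorname{Aut}D$ is a Lie group acting properly. This group contains the dilations $\delta_t(z,w)=(\sqrt t\,z,tw)$.

By Kaup–Matsushima–Ochiai [KMO], its Lie algebra $\mathfrak g$ consists of polynomial vector fields. The field $\mathcal E=w\partial_w+\frac12z\partial_z$ grades it:
$$\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_{-1/2}\oplus\mathfrak g_0\oplus\mathfrak g_{1/2}\oplus\mathfrak g_1 .$$
Here $\mathfrak g_{-1}=\mathbb R^k\partial_w$ and $\dim\mathfrak g_{-1/2}=2m$. The negative part acts transitively on each level set of $\operatorname{Im}w-H(z,z)$. The elements of $\mathfrak g_0$ generate linear automorphisms $(z,w)\mapsto(A'z,Aw)$ with $A$ real.

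Finally, a bounded domain that is homogeneous under a connected unimodular Lie group is symmetric (Hano [Ha]).

## 3. A boundary stratum with many peak functions

Assume the hypotheses of Theorem A. Until the last step of Section 6 we replace $\Omega$ by $\Omega_{\rm reg}$. This does not change $K=\overline\Omega$. Put $\partial\Omega=K\setminus\Omega$, and let $W$ be a ball about a Shilov boundary point such that $\Omega\cap W$ is definable.

Partition $\partial\Omega\cap V_{\rm reg}\cap W$ into finitely many definable connected real-analytic cells. A real submanifold $S$ is *generic* at $q$ if $T_qS+iT_qS=T_qV$. Call a cell *thin* if it is nowhere generic. By analyticity, every other cell is generic on a dense open subset.

Let $E$ be the union of $K\cap V_{\rm sing}$ and the closures of the thin cells. Let $W'$ be a smaller concentric ball, and put $E'=E\cup(K\setminus W')$.

**Lemma 3.1.** *There is a polynomial $P$ with $\sup_{E'}|P|<\sup_K|P|$.*

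*Proof.* Failure to span over $\mathbb C$ is a closed condition on real subspaces. By generic Whitney regularity, $E\cap V_{\rm reg}$ is therefore a finite union of thin analytic cells.

Choose a linear map $\nu:\mathbb C^N\to\mathbb C^n$ that is finite on $V$. Complexifying a local parametrization of a thin cell and composing with $\nu$ gives a holomorphic map of rank less than $n$. Its image is a countable union of complex submanifolds of dimension less than $n$. Hence $\nu(E)\subset\{u=-\infty\}$ for some plurisubharmonic $u\not\equiv-\infty$.

Since $W'$ meets the Shilov boundary, some polynomial $P_0$ satisfies $|P_0|>\sup_{K\setminus W'}|P_0|$ on a nonempty open subset of $\Omega$. Choose $y$ in that subset with $u(\nu(y))>-\infty$. For small $\epsilon>0$, the function $\log|P_0|+\epsilon\,u\circ\nu$ is larger at $y$ than its supremum on $E'$. So $y$ lies outside the polynomial hull of $E'$. ∎

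**Lemma 3.2.** *We have $\mu(\Gamma\backslash\Omega)<\infty$. Moreover, $\Omega\cap U$ is pseudoconvex for every small coordinate ball $U$ about a point of $K\setminus E'$.*

*Proof.* Only case (a) needs proof. Let $X^\circ\subset X$ be a smooth dense Zariski open set over which $\pi:\Omega\to X$ is a covering. Choose a normal crossing compactification of $X^\circ$. On each punctured polydisc chart, the Schwarz lemma bounds $\mu$ by a constant times the Poincaré volume. Finitely many smaller such charts cover $X^\circ$, so the volume is finite.

Now let $\Delta\subset U$ be an embedded polydisc whose Hartogs figure lies in $\Omega$. The map $\pi$ extends from the figure to a meromorphic map from $\Delta$ to a projective closure of $X$. Outside a proper analytic subset $A\subset\Delta$, the extension is holomorphic with values in $X^\circ$.

Along any path in $\Delta\setminus A$ starting in the figure, the extension lifts to $\Omega$. The lift is an analytic continuation of the inclusion $\Delta\to\mathbb C^N$, so it equals that inclusion. Thus $\Delta\setminus A\subset\Omega$, and $\Delta\setminus\Omega=\Delta\cap\partial\Omega\subset A$.

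No cell meeting $U$ is thin, and a generic submanifold lies in no proper analytic subset. Hence $\Delta\subset\Omega$. ∎

**Lemma 3.3.** *There is a definable real-analytic generic submanifold $S\subset\partial\Omega\setminus E'$, of real codimension $k\ge1$ in $V$, with the following property. There are complex affine functions $h_{1,p'},\dots,h_{k,p'}$, depending continuously on $p'\in S$ and vanishing at $p'$, such that*
$$\operatorname{Re}h_{i,p'}(q)\ge|q-p'|^2\qquad(q\in K),\tag{1}$$
*and the forms $\operatorname{Re}dh_{i,p'}$ are a basis of the conormal space of $S$ in $V$ at $p'$. Here $V$ may first be re-embedded.*

*Proof.* Re-embed $V$ by adding a large multiple of $P$ as a coordinate, and again call the ambient space $\mathbb C^N$. For $|a|<1$, the function $|q+a|^2$ then attains its maximum on $K$ only outside $E'$. It has no maximum in $\Omega$, by strict plurisubharmonicity. So every maximizer lies on a cell that is not thin.

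For such a cell $S$, the set
$$\mathcal N_S=\{(p',a):p'\in S,\ p'+a\perp T_{p'}S\}$$
is a manifold of real dimension $2N$. The pairs with $|a|<1$ and $p'$ a maximizer form a definable subset, because it suffices to maximize over $K\cap\overline{W'}$. The projections of these finitely many subsets cover the unit ball. One of them therefore has dimension $2N$ and contains an open subset of its $\mathcal N_S$.

For $(p',a)$ in this open subset, $h(q)=-2\langle q-p',p'+a\rangle$ satisfies (1). The normal vector $p'+a$ varies in an open set. Shrink $S$ around a generic point and choose $k$ continuous local sections giving independent conormals in $V$. ∎

## 4. Rescaling to a Siegel domain

Put $m=n-k$. After shrinking, an affine projection $(z,w)$ is a chart on $V$ in which
$$S=\{\rho=0\},\qquad \rho=\operatorname{Im}w-\varphi(s),\qquad s=(z,\operatorname{Re}w).$$
Here $s$ ranges over a box $I$, and $\varphi$ is definable and analytic with small differential. Use $(s,v)$, with $v=\rho$, as real coordinates. Let $A_s\subset\mathbb R^k$ be the set of small $v$ with $(s,v)\in\Omega$.

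**Lemma 4.1.** *Let $b$ be a definable function on $I\times(0,t_0)$. For $s_0$ outside a meagre set, $b(s,t)$ has a limit in $[-\infty,\infty]$ as $(s,t)\to(s_0,0)$.*

*Proof.* Replacing $b$ by $b/(1+|b|)$, assume that it is bounded. The limit $b_0(s)=\lim_{t\to0}b(s,t)$ exists by monotonicity. For each integer $l\geq1$, put
$$\tau_l(s)=\sup\{\tau\le t_0:\ |b(s,t)-b_0(s)|<1/l\text{ for all }t<\tau\}>0.$$
The functions $b_0$ and $\tau_l$ are definable, so they are all continuous outside a meagre set. At such points the joint limit exists. ∎

**Lemma 4.2.** *After shrinking $I$ and $t_0$, there is a smooth map $\psi(s,t)\in A_s$ with*
$$|\partial_s^\alpha\psi|\le Ct,\qquad|\partial_t\partial_s^\alpha\psi|\le C\qquad(|\alpha|\le2).$$

*Proof.* Since $S\subset\overline\Omega$, the definable function $\min(1,\operatorname{dist}(0,A_s))$ vanishes wherever it is continuous. After shrinking, definable choice and cell decomposition give a smooth definable $\psi(s,t)\in A_s$ with $|\psi|<t$.

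Let $b$ be bounded, smooth and definable. Its number of monotonicity intervals on coordinate lines is uniformly bounded, so $\int_I|\partial_{s_i}b(s,t)|\,ds$ is bounded in $t$. By Fatou's lemma, $\lim_{t\to0}\partial_{s_i}b(s,t)$ is finite almost everywhere, hence on a dense open set by definability. By Lemma 4.1, $\partial_{s_i}b$ is bounded after shrinking.

Applying this repeatedly to $\psi/t$ gives the first estimate. For fixed $s$, the limit of $\partial_t\partial_s^\alpha\psi$ is then finite by l'Hôpital's rule. Lemma 4.1 gives the second estimate after shrinking again. ∎

The next lemma thickens this family of graphs, using Bishop's method of analytic discs.

**Lemma 4.3.** *Let $G\subset\mathbb C^k$ be open and pseudoconvex. Let $R(x,u)\in\mathbb C^k$ be smooth for $x$ near $0\in\mathbb R^k$ and small $u>0$. Suppose that*
$$x+R(x,u)\in G,\qquad|\partial_x^\alpha R|\le Cu,\qquad|\partial_u\partial_x^\alpha R|\le C\qquad(|\alpha|\le2).$$
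*Then there is $c>0$ such that, for all small $t>0$, $G$ contains a ball of radius $ct$ with centre $O(t)$.*

*Proof.* Choose smooth functions $\chi,\chi_1:S^1\to[0,1]$ vanishing near $1$, with $\chi\not\equiv0$ and $\chi_1=1$ on $\operatorname{supp}\chi$.

Let $\mathcal H=W^{1,2}(S^1,\mathbb R^k)$, which embeds in the continuous functions. For $y\in\mathcal H$, let $P_ty$ be the value of its harmonic extension at $1-t$. Let $T_ty$ be the boundary value of the harmonic conjugate vanishing at $1-t$. The operators $T_t$ are uniformly bounded on $\mathcal H$, and $P_t\chi$ and $P_t\chi_1$ are comparable to $t$.

For $\sigma\in[0,1]$, put $u=\eta(t+\sigma\chi_1)$ and $N(x)=R(x(\cdot),u(\cdot))$. By the chain rule, $N$ has norm and Lipschitz constant $O(\eta)$ on a fixed small ball of $\mathcal H$, uniformly in $t$ and $\sigma$. Take $\eta$ and $\delta$ small, and $a,b\in\mathbb R^k$ with $|a|,|b|\le\delta$. The contraction principle gives a unique solution in that ball of
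$$x=a-\operatorname{Re}N(x)-T_ty,\qquad y=\operatorname{Im}N(x)+\chi b.$$
It is continuous in the parameters and uniformly Lipschitz in $(a,b)$. The function
$$f=x+N(x)+i\chi b=a-T_ty+iy$$
is the boundary of an analytic disc, and $f(1-t)=a+iP_ty$.

For $b=0$ the boundary lies in $G$, and if also $\sigma=0$ the disc is constant. For $\sigma=1$ we have $\eta\le u\le2\eta$ on $\operatorname{supp}\chi$, so there $x+N(x)$ lies in a fixed compact subset of $G$. Decreasing $\delta$, independently of $t$, keeps the boundary in $G$ for all $|b|\le\delta$. By the continuity principle, all the discs with $\sigma=1$ lie in $G$.

For these discs write $P_ty=(P_t\chi)(b+e(a,b))$. We have $|R|+|\partial_xR|=O(u)$ and $P_tu=O(\eta t)$. So $e$ has size and Lipschitz constant $O(\eta)$, and we choose $\eta$ at the outset to make both at most $1/4$. The image of $(a,b)\mapsto(a,b+e(a,b))$ then contains the ball of radius $\delta/2$ about $(0,e(0,0))$. The points $f(1-t)$ thus fill a ball of the required size. ∎

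Consider the functions
$$d(s,t;v)=\min\bigl(1,\operatorname{dist}(v,\mathbb R^k\setminus t^{-1}A_s)\bigr),$$
which are $1$-Lipschitz in $v$. Apply Lemma 4.1 for each $v\in\mathbb Q^k$. We obtain a point $p\in S$, fixed from now on, such that $d(s,t;\cdot)$ converges locally uniformly to a function $d_*$ as $(s,t)\to(s(p),0)$. The set $\widetilde{\mathcal C}=\{d_*>0\}$ is an open cone.

This cone is nonempty. In the slice $z=z(p)$, the inverse of the complexification of $x\mapsto x+i\varphi(z(p),x)$ straightens $S$ to $\mathbb R^k$. It carries the graphs of Lemma 4.2 to a family as in Lemma 4.3, and the slice of $\Omega$ is pseudoconvex near $p$ by Lemma 3.2. So this slice contains balls of radius $ct$ at distance $O(t)$ from $p$, which gives $d_*\not\equiv0$.

Keep the function $\rho$, translate $p$ to $0$, and change $w$ by linear terms and a quadratic polynomial in $z$, so that
$$\rho=\operatorname{Im}w-H(z,z)+O(|z|^3+|z||w|+|w|^2)$$
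with $H$ Hermitian. Put
$$\rho_\infty=\operatorname{Im}w-H(z,z),\qquad\widetilde D=\rho_\infty^{-1}(\widetilde{\mathcal C}).$$

For $p'\in S$ near $p$, let $L_{p'}$ be the complex linear map that preserves $z$ and satisfies $d\rho_{p'}\circ L_{p'}=\operatorname{Im}w$. It depends smoothly on $p'$, and $L_p$ is the identity.

A *frame* is a pair $x=(p',t)$ with $t>0$. We write $x\to p$ if $p'\to p$ and $t\to0$. Fix a small neighbourhood $U$ of $p$ with $\Omega\cap U$ pseudoconvex, and set
$$\alpha_x(y)=p'+L_{p'}\delta_ty,\qquad\Omega_x=\alpha_x^{-1}(\Omega\cap U).$$
By Taylor's formula, as $x\to p$ we have, locally uniformly,
$$t^{-1}\rho\circ\alpha_x\to\rho_\infty,\qquad t^{-1}h_{i,p'}\circ\alpha_x\to-i\beta_i\cdot w+Q_i(z).\tag{2}$$
Here the $\beta_i$ form a basis of $\mathbb R^k$, and the $Q_i$ are holomorphic quadratic forms.

**Proposition 4.4.** *As $x\to p$, every compact subset of $\widetilde D$ eventually lies in $\Omega_x$, and every point outside $\widetilde D$ is a limit of points outside $\Omega_x$. Each component of $\widetilde D$ is a Siegel domain.*

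*Proof.* The point $\alpha_x(y)$ has coordinates $(s,v)$ with $s\to s(p)$ and $v/t\to\rho_\infty(y)$. If $d_*(\rho_\infty(y))>0$, it eventually lies in $\Omega$, locally uniformly in $y$. Otherwise a change of $v$ by $o(t)$ moves it outside $\Omega$, and this changes $y$ by $o(1)$. This proves the first assertion.

Consequently the distance to the complement of $\Omega_x$ converges to the distance to the complement of $\widetilde D$. So $\widetilde D$ is pseudoconvex.

Let $\mathcal C$ be a component of $\widetilde{\mathcal C}$, and let $D=\rho_\infty^{-1}(\mathcal C)$. The slice $z=0$ of $D$ is a pseudoconvex tube, so $\mathcal C$ is convex. For $v\in\mathcal C$, the discs $\zeta\mapsto(\zeta z,\,iv+iH(z,z))$ have boundary in $D$ and shrink to a point of $D$ as $z\to0$. Their centres therefore lie in $D$. Hence $\mathcal C+H(z,z)\subset\mathcal C$, and $H(z,z)\in\overline{\mathcal C}$.

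By (1) and (2), there is $c>0$ with
$$\beta_i\cdot\operatorname{Im}w+\operatorname{Re}Q_i(z)\ge c|z|^2\quad\text{on }\overline D.$$
Taking $z=0$ shows that $\mathcal C$ contains no line. Taking $\operatorname{Im}w=H(z,z)$ and averaging over $z$ and $iz$ gives $\beta_i\cdot H(z,z)\ge c|z|^2$. ∎

Fix such a component $D$ and a closed Euclidean ball $B\subset D$ with centre $o$.

From now on, limits of sequences are taken along a nonprincipal ultrafilter, and "for large $j$" refers to that ultrafilter. Every locally bounded sequence of holomorphic maps then converges locally uniformly. For frames $x_j=(p_j,t_j)$ we write $\alpha_j=\alpha_{x_j}$.

**Lemma 4.5.** *Let $x_j\to p$.*

*(i) Let $Y$ be a connected complex manifold. Let $f_j$ be holomorphic maps to $\Omega$, defined on any given compact subset of $Y$ for large $j$. Suppose that $\alpha_j^{-1}f_j(y_j)$ is bounded for some relatively compact sequence $y_j$. Then $\alpha_j^{-1}f_j$ is defined and uniformly bounded on each compact set for large $j$.*

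*(ii) There is $c>0$ with $\mu(\alpha_j(B))\ge c$ for large $j$.*

*Proof.* (i) The functions $t_j^{-1}h_{i,p_j}\circ f_j$ have positive real part and are bounded at $y_j$. By Harnack's inequality and the Cauchy–Riemann equations, they are locally uniformly bounded. By (1), $|f_j-p_j|=O(\sqrt{t_j})$. Write $f_j=p_j+L_{p_j}(z,w)$. Then
$$-i\beta_i(p_j)\cdot w=h_{i,p_j}(f_j)+O(t_j)=O(t_j),$$
where $\beta_i(p_j)\to\beta_i$. So $z=O(\sqrt{t_j})$ and $w=O(t_j)$.

(ii) The function $z$ is affine on $\mathbb C^N$. By (1), the maps
$$F_j=\left(\frac{(z-z(p_j))/\sqrt{t_j}}{1+h_{1,p_j}/t_j},\ \frac1{1+h_{1,p_j}/t_j},\dots,\frac1{1+h_{k,p_j}/t_j}\right)$$
are uniformly bounded on all of $\Omega$. By (2), $F_j\circ\alpha_j$ converges to an injective map on $D$. The definition of $\mu$ gives the bound. ∎

## 5. A Kazhdan–Margulis lemma at the boundary

For $\gamma\in\Gamma$ and a frame $x$ near $p$, put
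$$\gamma_x=\alpha_x^{-1}\gamma\alpha_x,\qquad\|\gamma\|_x=\sup_B|\gamma_x-\mathrm{id}|,\qquad\varepsilon(x)=\inf_{\gamma\ne1}\|\gamma\|_x .$$
We set $\|\gamma\|_x=\infty$ if $\gamma_x$ is not defined on $B$. Proper discontinuity and the identity theorem give $\varepsilon(x)>0$. Our aim is to find frames tending to $p$ on which $\varepsilon$ is bounded below. For a vector field $\xi$, write $\|\xi\|=\sup_B|\xi|$.

**Lemma 5.1.** *Let $x_j\to p$ and $\phi_j=(\gamma_j)_{x_j}$. Suppose that $\phi_j(y_j)=y_j'$, with $y_j$ and $y_j'$ in a fixed compact subset of $D$. Then $\phi_j$ converges to an automorphism of $D$, and $(\gamma_j^{-1})_{x_j}$ converges to its inverse.*

*Proof.* By Lemma 4.5, the two sequences have limits $\phi,\phi':D\to\mathbb C^n$. These are mutually inverse near $\lim y_j$ and $\lim y_j'$. By Hurwitz's theorem, every point of $\phi(D)$ has a neighbourhood contained in $\Omega_{x_j}$ for large $j$. Proposition 4.4 gives $\phi(D)\subset\widetilde D$, and connectedness gives $\phi(D)\subset D$. The same holds for $\phi'$, and the identity theorem finishes the proof. ∎

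The next lemma is H. Cartan's iteration argument, applied to varying domains.

**Lemma 5.2.** *Let $x_j\to p$, $\gamma_j\ne1$ and $r_j=\|\gamma_j\|_{x_j}\to0$. Then $((\gamma_j)_{x_j}-\mathrm{id})/r_j$ converges on $D$ to some $\xi\in\mathfrak g$ with $\|\xi\|=1$.*

*Proof.* Write $\phi_j^l=(\gamma_j^l)_{x_j}$. By Lemma 5.1, $\phi_j\to\mathrm{id}$.

Let $K_1\supset B$ be compact in $D$, and let $K_2\subset D$ be a compact neighbourhood of $K_1$. Choose $\delta>0$ so small that every holomorphic map within $\delta$ of the identity on $K_2$ has differential within $1/2$ of the identity on the closed $\delta$-neighbourhood of $K_1$.

Let $l_j\ge2$ be the first exponent for which $\phi_j^l$ fails to be within $\delta$ of the identity on $K_2$. For $y\in K_1$ and $l\le l_j$, the identity
$$\phi_j^l(y)-y=\sum_{i=0}^{l-1}\bigl(\phi_j^i(\phi_jy)-\phi_j^i(y)\bigr)$$
gives
$$\tfrac l2|\phi_jy-y|\le|\phi_j^ly-y|\le\tfrac{3l}2|\phi_jy-y|.$$
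Since $\gamma_j\ne1$, the left inequality shows that $l_j$ is finite. It also gives $|\phi_j-\mathrm{id}|\le2\delta/(l_j-1)$ on $K_1$.

If $l_jr_j\to0$, the right inequality and Lemma 5.1 would give $\phi_j^{l_j}\to\mathrm{id}$ on $K_2$, contrary to the definition of $l_j$. Hence $|\phi_j-\mathrm{id}|=O(r_j)$ on $K_1$. So the limit $\xi$ exists on $D$, and $\|\xi\|=1$.

For small $s\ge0$, the iterates $\phi_j^{\lfloor s/r_j\rfloor}$ are Euler approximations to the time-$s$ flow of $\xi$, and they converge to it on $B$. By Lemma 5.1 these flow maps extend to automorphisms of $D$. They form a continuous local one-parameter semigroup in $\operatorname{Aut}D$ with generator $\xi$. Hence $\xi\in\mathfrak g$. ∎

**Lemma 5.3.** *Let $\mathfrak a\subset\mathfrak g$ be abelian. Then evaluation $\mathfrak a\to\mathbb C^n$ is injective at a dense set of points of the quadric $S_\infty=\{\rho_\infty=0\}$.*

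*Proof.* If a nonzero $\xi\in\mathfrak a$ vanishes at $y\in D$, then $y$ is fixed by a nontrivial compact torus in the abelian Lie group $\overline{\exp\mathfrak a}$. There are only countably many such tori, and each has a nowhere dense fixed set. So we can choose $y\in D$ at which no nonzero element of $\mathfrak a$ vanishes.

Suppose that $\xi(y)=i\xi'(y)$ with $\xi,\xi'\in\mathfrak a$. By commutativity, this relation persists along the orbit of $y$. Thus
$$s+is'\longmapsto\exp(s\xi')\exp(s'\xi)\,y$$
is a holomorphic map $\mathbb C\to D$. It is constant, so $\xi=\xi'=0$.

A real basis $\xi_1,\dots,\xi_r$ of $\mathfrak a$ is therefore linearly independent over $\mathbb C$ at $y$. So $\xi_1\wedge\dots\wedge\xi_r$ is a nonzero polynomial. It cannot vanish on an open subset of the generic submanifold $S_\infty$. ∎

**Proposition 5.4.** *There is $\eta>0$ with the following property. If $x=(p',t)$ and $|p'-p|,\ t,\ \varepsilon(x)<\eta$, then there is a frame $x'=(p'',t')$ with*
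$$|p''-p'|\le\sqrt t,\qquad t'\le t/2,\qquad\varepsilon(x')\ge2\varepsilon(x).$$
*Here distances are measured in the chart.*

*Proof.* Otherwise there are frames $x_j\to p$ with $\varepsilon_j=\varepsilon(x_j)\to0$ for which no such $x'$ exists. Let $\Lambda$ be the set of limits
$$\lim\frac{(\gamma_j)_{x_j}-\mathrm{id}}{\varepsilon_j},\qquad\gamma_j\ne1,\quad\|\gamma_j\|_{x_j}=O(\varepsilon_j).$$
By Lemma 5.2, $\Lambda\subset\mathfrak g$, and every $\xi\in\Lambda$ has $\|\xi\|\ge1$.

*The span $\mathfrak a$ of $\Lambda$ is abelian.* Let $\gamma_j,\gamma_j'$ give $\xi,\xi'\in\Lambda$. Taylor expansion gives
$$(\gamma_j\gamma_j')_{x_j}-(\gamma_j'\gamma_j)_{x_j}=\varepsilon_j^2\bigl(d\xi(\xi')-d\xi'(\xi)+o(1)\bigr).$$
The commutator $(\gamma_j'\gamma_j)^{-1}\gamma_j\gamma_j'$ therefore has norm $O(\varepsilon_j^2)$. For large $j$ this is less than $\varepsilon_j$, so the commutator is trivial. Hence $[\xi,\xi']=0$.

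*Moving the frame.* By Lemma 5.3, choose $q\in S_\infty$ with $|q|<1/2$ at which evaluation on $\mathfrak a$ is injective. By (2) there are points $p_j'\in S$ with $\alpha_j^{-1}(p_j')\to q$. They satisfy $|p_j'-p_j|\le\sqrt{t_j}$ for large $j$.

Consider the affine maps $g_j=\alpha_j^{-1}\alpha_{(p_j',t_j)}$. Since $L_{p_j}^{-1}L_{p_j'}=\mathrm{id}+O(\sqrt{t_j})$, their linear parts have the form
$$(z,w)\mapsto\bigl(z,\ (1+o(1))w+O(1)z\bigr).$$
So they converge to an invertible affine map $g$ with $g(0)=q$. By (2), $g$ preserves $\rho_\infty$, and hence preserves $D$.

As $\tau\to0$, the point $g\delta_\tau(o)$ tends to $q$, and $\delta_\tau^{-1}$ expands every vector by at least $\tau^{-1/2}$. The fields in $\mathfrak a$ are polynomial, and evaluation at $q$ is injective. We can therefore fix $\tau\le1/2$ such that
$$\|(g\delta_\tau)^*\xi\|\ge3\|\xi\|\qquad(\xi\in\mathfrak a).\tag{3}$$

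Put $x_j'=(p_j',\tau t_j)$. By the choice of $x_j$, there are $\gamma_j\ne1$ with $\|\gamma_j\|_{x_j'}<2\varepsilon_j$. By Lemma 5.2, $((\gamma_j)_{x_j'}-\mathrm{id})/\varepsilon_j$ converges on $D$ to a field $\xi'$ with $\|\xi'\|\le2$.

Conjugating by the affine maps $g_j\delta_\tau$, we see that $((\gamma_j)_{x_j}-\mathrm{id})/\varepsilon_j$ converges to a field $\xi$ with $(g\delta_\tau)^*\xi=\xi'$. Then $\xi\in\Lambda$, so $\|\xi\|\ge1$. This contradicts (3). ∎

**Corollary 5.5.** *There are frames $x_j\to p$ with $\varepsilon(x_j)\ge\eta$.*

*Proof.* Start from $(p,t)$ with $t$ small, and apply Proposition 5.4 as long as $\varepsilon<\eta$. The centres stay within $\sqrt t/(1-2^{-1/2})$ of $p$, so the proposition continues to apply. Each step at least doubles $\varepsilon$, so the process stops. Now let $t\to0$. ∎

## 6. Proof of Theorem A

**Step 1: recurrence.** Take the frames of Corollary 5.5 and put $B_j=\alpha_j(B)$. Let $N_j$ be the number of $\gamma\in\Gamma$ with $\gamma B_j\cap B_j\ne\emptyset$.

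Suppose that $N_j\to\infty$. Lemma 5.1 then produces infinitely many $\phi^{(i)}\in\operatorname{Aut}D$ with $\phi^{(i)}B\cap B\ne\emptyset$ and
$$\sup_B\bigl|(\phi^{(i)})^{-1}\phi^{(l)}-\mathrm{id}\bigr|\ge\eta\qquad(i\ne l).$$
This is impossible, since these automorphisms lie in a compact set.

So, along a subsequence, $N_j$ is bounded and $\mu(B_j)\ge c$ by Lemma 4.5. The images of the $B_j$ in $\Gamma\backslash\Omega$ then have volume bounded below. The total volume is finite, so some point lies in infinitely many of these images. After passing to a subsequence and reindexing, we have $y\in\Omega$ and $\gamma_j\in\Gamma$ with $\gamma_jy\in B_j$.

**Step 2: $\Omega\cong D$.** By Lemma 4.5, the maps $f_j=\alpha_j^{-1}\gamma_j$ converge to a map $f:\Omega\to\mathbb C^n$ with $f(y)\in B$. Their inverses $g_j=\gamma_j^{-1}\alpha_j$ are bounded, so they converge on $D$ to a map $g$. Near $y$ we have $g\circ f=\mathrm{id}$. As in Lemma 5.1, $f$ is injective and $f(\Omega)\subset D$.

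The injective maps $f\circ g_j$ take values in $f(\Omega)\subset D$ and converge to the identity near $f(y)$. Since $D$ has a bounded realization, they converge to the identity on all of $D$. By Hurwitz's theorem, every point of $D$ lies in the image of one of them. Hence $f(\Omega)=D$.

**Step 3: $G=\operatorname{Aut}D$ is unimodular.** Regard $\Gamma$ as a discrete subgroup of $G$. Let $\mathcal F\subset D$ and $\mathcal F'\subset G$ be measurable fundamental domains for its left actions. The first exists because $\Gamma$ acts freely off a null set. Let $dg$ be left Haar measure, and choose a nonzero function $\psi\ge0$ in $C_c(D)$.

Both $\mathcal F'\times D$ and $G\times\mathcal F$ are fundamental domains for the diagonal action of $\Gamma$. Therefore
$$\operatorname{vol}(\mathcal F')\int_D\psi\,d\mu=\int_{\mathcal F}\int_G\psi(g^{-1}y)\,dg\,d\mu(y).$$
The inner integral on the right is bounded, by properness. So $\operatorname{vol}(\mathcal F')<\infty$. Right translates of $\mathcal F'$ are again fundamental domains and have the same volume. Hence $G$ is unimodular and $\Gamma$ is a lattice.

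**Step 4: $D$ is symmetric.** We use a trace argument of the kind found in [KMO] and [V]. Fix $e\in\mathcal C$, and put $y=(0,ie)$ and $a=e\,\partial_w$.

A field $\xi\in\mathfrak g_\lambda$ with $\lambda>0$ that vanishes at $y$ is zero. Indeed, $\operatorname{ad}\xi$ is nilpotent by the grading, and semisimple because the isotropy group is compact. So $\lambda\xi=[\mathcal E,\xi]=0$.

For $\xi\in\mathfrak g_{1/2}$, homogeneity gives $\xi(y)\in\mathbb C^m\times0$. Hence $\dim\mathfrak g_{1/2}\le2m$. For $\xi\in\mathfrak g_1$, it gives $\xi(y)=-\frac12[a,[a,\xi]]\in\mathfrak g_{-1}$. Hence $(\operatorname{ad}a)^2:\mathfrak g_1\to\mathfrak g_{-1}$ is injective. By unimodularity,
$$0=\operatorname{tr}\operatorname{ad}\mathcal E=(\dim\mathfrak g_1-k)+\tfrac12(\dim\mathfrak g_{1/2}-2m).$$
Both terms are nonpositive, so $\dim\mathfrak g_1=k$. It follows that $[a,\mathfrak g_0]=\mathfrak g_{-1}$.

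Thus the linear automorphisms have an open orbit through every $e\in\mathcal C$, and so act transitively on $\mathcal C$. Hence $D$ is homogeneous under the unimodular group $G^0$. By Hano's theorem it is symmetric.

**Step 5: smoothness.** Return to the original domain $\Omega$. We have a biholomorphism $f$ from $\Omega_{\rm reg}$ onto a bounded convex symmetric domain. It extends holomorphically to the normalization of $\Omega$, and the extension takes values in the open domain by the maximum principle.

Suppose that regular points $y_j$ converge in the normalization to a point over $\Omega_{\rm sing}$. Then $f(y_j)$ converges in the domain, so $y_j$ converges in $\Omega_{\rm reg}$. This is a contradiction, and hence $\Omega=\Omega_{\rm reg}$. ∎

## 7. Proof of Theorem B

We may assume that $n=\dim Z\ge1$. In this section $\mathfrak g=\operatorname{Lie}\mathbf G(\mathbb R)$. A holomorphic tangent vector at $z\in Z_{\rm reg}$ is a nilpotent element $\theta\in\mathfrak g_z^{-1,1}$. Its adjoint for the Hodge metric is $\bar\theta$, and the corresponding real tangent vector is induced by $\theta+\bar\theta\in\mathfrak g$.

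Let $\mathbf M$ be the Zariski closure of $\Gamma$, with real Lie algebra $\mathfrak m$. By Chevalley's theorem, $\mathbf M$ is the stabilizer of a line $\mathbb Rv$ in a tensor representation. Let $N(z)=\|v\|_z^2$ be the squared Hodge norm of $v$.

**Step 1: every $\theta$ lies in $\mathfrak m_{\mathbb C}$.** The flat connection is the sum of the Hodge connection, the Higgs field and its adjoint. Along a horizontal holomorphic curve with velocity $\theta$, this gives
$$\partial N=-2\langle\theta v,v\rangle,\qquad\partial\bar\partial N=2\|\theta v\|^2+2\|\bar\theta v\|^2.$$
Consequently
$$\tfrac12N^2\,\partial\bar\partial\log N=\bigl(\|\theta v\|^2\|v\|^2-|\langle\theta v,v\rangle|^2\bigr)+\bigl(\|\bar\theta v\|^2\|v\|^2-|\langle\bar\theta v,v\rangle|^2\bigr)\ge0.\tag{4}$$
The form $d^c\log N$ is bounded. It is $\Gamma$-invariant because $\Gamma$ preserves $\mathbb Rv$.

Let $\omega$ be a closed invariant $(1,1)$-form on $\mathbf D$ that is positive in horizontal directions [GS]. The orbifold $\Gamma\backslash\mathbf D$ is complete, so it has compactly supported cutoff functions $0\le\chi_R\le1$ with $\chi_R\to1$ and $|d\chi_R|=O(1/R)$. Stokes' theorem for analytic sets and finiteness of volume give
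$$\int_{\Gamma\backslash Z}\chi_R\,dd^c\log N\wedge\omega^{n-1}=-\int_{\Gamma\backslash Z}d\chi_R\wedge d^c\log N\wedge\omega^{n-1}=O(1/R).$$
So (4) vanishes identically on $Z_{\rm reg}$. Equality in Cauchy–Schwarz gives $\theta v,\bar\theta v\in\mathbb Cv$. Thus $\theta,\bar\theta\in\mathfrak m_{\mathbb C}$.

The Lie algebra generated by $\theta$ and $\bar\theta$ is closed under adjoints. It is therefore reductive, and its centre acts semisimply. The nilpotent element $\theta$ lies in its derived algebra. Hence $\theta+\bar\theta\in\mathfrak l:=[\mathfrak m,\mathfrak m]$.

**Step 2: $Z$ is an orbit.** The stabilizer $H$ of $Z$ in $\mathbf M(\mathbb R)$ is closed and definable, so it has finitely many components. It contains $\Gamma$, so $H^0$ is Zariski dense in $\mathbf M^0$. A linear Lie algebra and its algebraic hull have the same derived algebra [B, 7.9]. Hence $\mathfrak l\subset\operatorname{Lie}H$.

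Let $L$ be the identity component of the real points of the derived group of $\mathbf M^0$. It preserves $Z$, and by Step 1 its orbits in $Z_{\rm reg}$ are open. Since $Z_{\rm reg}$ is connected, it is a single orbit. This orbit is closed in $\mathbf D$, because $L$ is closed and $\mathbf K$ is compact. Thus $Z=Lz$.

**Step 3: $Z$ is symmetric.** Put $\mathfrak p=\{\theta+\bar\theta:\theta\in T_zZ\}$. Then
$$\mathfrak l=(\mathfrak l\cap\mathfrak g_z^{0,0})\oplus\mathfrak p,$$
and the first summand is the isotropy algebra. The Cartan involution at $z$ acts as $+1$ and $-1$ on these summands. So $\mathfrak l$ is reductive with centre acting semisimply, and this is a Cartan decomposition. The radical of $[\mathfrak m,\mathfrak m]$ consists of nilpotent elements, so $\mathfrak l$ is semisimple.

Therefore $Z$ is the symmetric space of $L$, and its complex structure is invariant. It is a Hermitian symmetric domain. If $\Gamma\subset\mathbf G(\mathbb Z)$, then $\mathbf M^0$ and its derived group are defined over $\mathbb Q$. ∎
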